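# Every ergodic stationary measure on a flag manifold is exact dimensional, and so are its disintegrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be any probability on $\mathrm{GL}_d(\mathbb R)$ with finite first moment. We prove that every ergodic $\mu$-stationary measure on every flag manifold is exact dimensional. The same holds for its conditional measures over any smaller flag manifold, and the dimensions satisfy a Ledrappier–Young formula. We assume no discreteness, uniqueness, irreducibility or simplicity of the spectrum, and we allow zero exponents. The result follows from a theorem on linear cocycles over an arbitrary ergodic base. The method also gives exact dimensionality of contracting stationary measures of random $C^{1+\theta}$ diffeomorphisms with non-discrete driving measure. This settles a question of Ledrappier and Lessa, and the contracting case of a question of Brown and Rodriguez Hertz.

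## 1. Introduction

A probability $\nu$ on a metric space is *exact dimensional* with dimension $\delta$ if $\log\nu(B(x,r))/\log r\to\delta$ as $r\to0$ for $\nu$-a.e. $x$. A probability $\mu$ on $\mathrm{GL}_d(\mathbb R)$ has *finite first moment* if $\log\|g\|$ and $\log\|g^{-1}\|$ are integrable. We write $\mathrm{KL}$ for relative entropy.

### 1.1 Previous results

Lessa [Le], extending Ledrappier [L1] and Hochman–Solomyak [HS], considered an ergodic stationary measure on complete flags and its conditional measures on the circles obtained by forgetting the $i$-th subspace. He proved that they are exact dimensional, with dimension $\kappa_i/(\chi_i-\chi_{i+1})$. He assumed that the entropy $\kappa_i$ is positive and that the measure is the unique stationary lift of its projection.

The best later results that I know are the following.

* Rapaport [Ra] proved exact dimensionality on projective space when $\mu$ is finitely supported, strongly irreducible and proximal.
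* Ledrappier and Lessa [LL1, LL2] proved it for the laws of the unstable Oseledets flags when $\mu$ is countably supported. For general $\mu$ they treat fibres with a single exponent and obtain a lower bound for the total dimension. They ask whether countability can be weakened [LL2, §1.3].
* Brown and Rodriguez Hertz [BRH, Corollary 2.7] treat random $C^{1+\theta}$ diffeomorphisms with negative exponents, and Brown and Lee [BL] treat nonzero exponents. For random walks, both papers require a discrete driving measure of finite Shannon entropy. Whether these hypotheses are needed is stated as open in [BRH, §2.5].
* Mukherjee [Mu] allows non-discrete driving measures and $C^1$ maps, provided all exponents are equal and negative.

### 1.2 The result for flags

For $J\subset\{1,\dots,d-1\}$, let $\mathrm{Fl}_J$ be the manifold of flags $(S_j)_{j\in J}$ in $\mathbb R^d$ with $\dim S_j=j$. Let $\nu$ be an ergodic $\mu$-stationary measure on $\mathrm{Fl}_J$, and fix $J'\subset J$. Disintegrate $\nu=\int\nu_{F'}\,d\nu'(F')$ over $\mathrm{Fl}_{J'}$, and put
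$$\kappa=\iint \mathrm{KL}(g\nu_{F'}\,\|\,\nu_{gF'})\,d\mu(g)\,d\nu'(F').$$
When $J'=\emptyset$, we have $\nu_{F'}=\nu$, and $\kappa$ is the Furstenberg entropy.

Choose an ergodic stationary lift $\hat\nu$ of $\nu$ to complete flags. Any extreme point of the nonempty compact convex set of stationary lifts will do. As in [Le], define $\chi_1,\dots,\chi_d$ by
$$\chi_1+\dots+\chi_a=\iint\log|\det(g|_{S_a})|\,d\mu\,d\hat\nu .$$
These numbers need not be decreasing. Set
$$\Phi=\{(a,b):1\le a<b\le d,\ [a,b)\cap J\ne\emptyset,\ [a,b)\cap J'=\emptyset\},$$
and let $n(\alpha)$ be the number of $(a,b)\in\Phi$ with $\chi_a-\chi_b=\alpha$.

**Theorem A.** *Let $\mu$ have finite first moment, and let $\nu$ be any ergodic stationary measure on $\mathrm{Fl}_J$. Then $\nu_{F'}$ is exact dimensional for $\nu'$-a.e. $F'$. There are numbers $\gamma(\alpha)\in[0,n(\alpha)]$, for $\alpha\ge0$, with $\gamma(0)$ an integer, such that*
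$$\dim\nu_{F'}=\sum_{\alpha\ge0}\gamma(\alpha),\qquad \kappa=\sum_{\alpha\ge0}\alpha\,\gamma(\alpha).$$
*In particular, $\nu$ itself is exact dimensional.*

In Lessa's setting $\Phi=\{(i,i+1)\}$. So his conditional measures are always exact dimensional, and there are three cases:

* if $\chi_i>\chi_{i+1}$, the dimension is $\kappa_i/(\chi_i-\chi_{i+1})\le1$;
* if $\chi_i=\chi_{i+1}$, then $\kappa_i=0$ and the dimension is $0$ or $1$;
* if $\chi_i<\chi_{i+1}$, then $\kappa_i=0$ and the dimension is $0$.

Theorem A goes beyond §1.1 in two independent ways. First, $\mu$ need not be discrete, which removes countability from [LL2, Theorem 2.2]. Second, $\nu$ need not be contracting or hyperbolic. To my knowledge, this generality is new even for finitely supported $\mu$.

Ergodicity cannot be dropped, since every measure is stationary for $\mu=\delta_{\mathrm{id}}$. An irrational rotation shows that the term $\gamma(0)$ is needed.

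### 1.3 The results for skew products

A *system* is a map $F(z,x)=(Sz,f_zx)$ of $\mathcal Z\times M$, together with an ergodic $F$-invariant probability $m=\int\delta_z\otimes m_z\,d\eta(z)$. Here $\mathcal Z$ is a standard Borel space, $S$ is Borel and possibly non-invertible, $M$ is a closed manifold, and $z\mapsto f_z\in\mathrm{Diff}^1(M)$ is Borel. Write $f^n_z=f_{S^{n-1}z}\circ\dots\circ f_z$, and $K_z=\{x:(z,x)\in K\}$ for $K\subset\mathcal Z\times M$.

The natural extension is a stationary ergodic process $(Z_n,X_n)_{n\in\mathbb Z}$ with marginal $m$ and $(Z_{n+1},X_{n+1})=F(Z_n,X_n)$. The $\sigma$-algebras $\sigma(Z_{-k})$ increase with $k$.

A *quotient* is an a.e. defined Borel map $\pi$ from $\mathcal Z\times M$ to a standard Borel space with the following property: if $Y_n=\pi(Z_n,X_n)$, then $Y_1$ is a.s. a Borel function of $(Z_0,Y_0)$. Its *entropy* is the conditional mutual information
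$$h(\pi)=I(Z_{-1};Y_0\mid Z_0)=\mathbb E\,\mathrm{KL}\big(\mathrm{law}(Y_0\mid Z_{-1})\,\big\|\,\mathrm{law}(Y_0\mid Z_0)\big).$$
For $\pi(z,x)=x$ this equals $h(m):=\int\mathrm{KL}(f_zm_z\|m_{Sz})\,d\eta$.

A system is *projective* if $M=\mathbf P(\mathbb R^d)$ and $f_z$ is induced by a Borel map $A:\mathcal Z\to\mathrm{GL}_d(\mathbb R)$ with $\log\|A^{\pm1}\|\in L^1(\eta)$. Consider the smallest space of the forward Oseledets filtration at $z$ that contains the line $x$. Its index is $F$-invariant, hence a.e. constant. Denote this space and the ones below it by
$$W^0_z\supsetneq W^1_z\supsetneq\dots\supsetneq W_z^{p}\supsetneq W^{p+1}_z=0,$$
with exponents $\lambda_0>\dots>\lambda_p$. Put $\alpha_j=\lambda_0-\lambda_j$.

Let $\pi_j(z,x)$ be the image of $x$ in $\mathbf P(W^0_z/W^{j+1}_z)$, where quotient spaces are identified with orthogonal complements. Write $Y^j_n=\pi_j(Z_n,X_n)$ and $h_j=h(\pi_j)$. Let $\pi_{-1}$ and $Y^{-1}_n$ be constant.

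**Theorem B.** *Every projective system has the following properties.*

1. *$0=h_0\le h_1\le\dots\le h_p=h(m)<\infty$.*
2. *There is an integer $\gamma_0$ such that $\mathrm{law}(Y^0_0\mid Z_0)$ is a.s. a finite sum of smooth measures on compact $\gamma_0$-dimensional submanifolds.*
3. *Put $\gamma_j=(h_j-h_{j-1})/\alpha_j$ for $j\ge1$. For a.e. $z$, the measure $m_z$ is exact dimensional with dimension $\gamma_0+\dots+\gamma_p$.*
4. *For $-1\le i<j\le p$, the measure $\mathrm{law}(Y^j_0\mid Z_0,Y^i_0)$ is a.s. exact dimensional with dimension $\gamma_{i+1}+\dots+\gamma_j$.*

Theorem B also covers invertible affine maps, and any other action with an equivariant smooth embedding in a projective space.

**Theorem C.** *Let $0<\theta\le1$, and consider a system with*
$$\int\big(\log^+\|f_z\|_{C^{1+\theta}}+\log^+\|f_z^{-1}\|_{C^1}\big)\,d\eta<\infty .$$
*Suppose that its distinct fibre Lyapunov exponents $-\alpha_1>\dots>-\alpha_p$ are all negative. For $0\le j<p$, define a relation in the fibre over $z$ by*
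$$x\sim_jx'\iff\limsup_n\tfrac1n\log\operatorname{dist}(f_z^nx,f^n_zx')\le-\alpha_{j+1},$$
*and let $\sim_p$ be equality.*

*There are quotients $\pi_j$ whose fibrewise level sets, on a set of full measure, are the $\sim_j$-classes. Their entropies satisfy $0=h_0\le\dots\le h_p=h(m)<\infty$. For a.e. $z$, the measure $m_z$ is exact dimensional and*
$$\dim m_z=\sum_{j=1}^p\frac{h_j-h_{j-1}}{\alpha_j}.$$

Taking $m=\mu^{\mathbb N}\otimes\nu$ removes both discreteness and finite entropy from [BRH, Corollary 2.7]. I do not treat nonlinear systems with exponents of mixed sign, or with only $C^1$ regularity.

### 1.4 Method and credits

The upper bound for the dimension in [LL1] uses a counting argument on trajectories, and this is where discreteness enters. We instead reveal the past $Z_{-1},Z_{-2},\dots$ one step at a time, and follow the conditional probability of the cube of size $e^{-t}$ that contains $X_0$. Between steps $t/\alpha_{j+1}$ and $t/\alpha_j$, its logarithm grows at rate $h_j$. Each of the two inequalities comes from a supermartingale.

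The filtration by quotients comes from Ledrappier–Young [LY], as adapted in [Fe, Ra, LL1]. The use of mutual information follows [Le], and $h_0=0$ is Ledrappier's invariance principle [L2]. Bounding likelihood ratios by Markov's inequality is the device of Algoet–Cover [AC]. Tong [To] also replaces maximal inequalities by information comparisons, in a deterministic setting. Lemma 5 is a classical argument of Furstenberg and Zimmer [Fu, Zi], and the cone estimate in §5 is standard Pesin theory.

We use the Oseledets theorem [Ar] and the basic properties of mutual information [Gr] freely.

## 2. Two information inequalities

Fix a system. Embed $M$ smoothly in some $\mathbb R^D$ and use the Euclidean distance. This does not affect dimensions or exponential rates.

For $t\in\mathbb N$, partition $M$ by a grid of half-open cubes of diameter $e^{-t}$. There are at most $Ce^{Dt}$ cells, and a set of diameter at most $2e^{-t}$ meets a bounded number of them. Let $Q_t$ be the cell containing $X_0$. For a cell $q$, put
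$$p_k(q)=\mathbb P(X_0\in q\mid Z_{-k}),\qquad L_t(k)=-\log p_k(Q_t)\ge0 .$$
For real $u\ge0$, $L_t(u)$ means $L_t(\lfloor u\rfloor)$.

Markov's inequality and the Borel–Cantelli lemma give the following principle.

**(M)** *Suppose that for each $t$ we have at most polynomially many nonnegative random variables, all with expectation at most $C$. Then almost surely their logarithms are bounded above by $O(\log t)$, uniformly.*

Accordingly, estimates with error $o(t)$ will hold almost surely and uniformly in $0\le k\le k'\le bt$, for any fixed $b$. We may therefore apply them at random times.

Call $k$ *$K$-good* if $(Z_{-k},X_{-k})\in K$. If $m(K)>0$ and $a>0$, Birkhoff's theorem shows that the last $K$-good time $k\le at$ satisfies $k=at+o(t)$.

**Lemma 1.**

(a) *For $k\le k'$, we have $L_t(k')\le L_t(k)+o(t)$.*

(b) *Let $K$ be Borel, and suppose that $f^k_z(K_z)$ meets at most $N_{t,k}$ cells for every $z$. Then $L_t(k)\le\log N_{t,k}+o(t)$ at $K$-good times $k$. In particular, $L_t(0)\le Dt+o(t)$.*

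(c) *If $L_t(0)/t\to\delta$ a.s., then a.e. $m_z$ is exact dimensional with dimension $\delta$.*

*Proof.* Conditioning on $Z_{-k'}$ gives
$$\mathbb E[p_k(Q_t)/p_{k'}(Q_t)]\le\mathbb E\sum_qp_k(q)=1.$$
Conditioning on $Z_{-k}$ gives $\mathbb E[\mathbf 1_{\{k\text{ is }K\text{-good}\}}/p_k(Q_t)]\le N_{t,k}$. Now (a) and (b) follow from (M).

The closed ball $B_t=B(X_0,e^{-t})$ contains $Q_t$. The $e^{-t}$-neighbourhoods of the cells have bounded overlap, so $\mathbb E[m_{Z_0}(B_t)/p_0(Q_t)]\le C$. Hence $-\log m_{Z_0}(B_t)=L_t(0)+o(t)$, which proves (c). ∎

**Definition.** Let $\pi$ be a quotient and let $s>0$.

* $\pi$ is *$s$-fine* if there is a Borel set $K$ with $m(K)>0$ such that, for a.e. $z$, all $n\ge n_0(z)$ and all $x,x'\in K_z$,
$$\pi(z,x)=\pi(z,x')\ \Longrightarrow\ \operatorname{dist}(f^n_zx,f^n_zx')\le e^{-sn}.$$
* $\pi$ is *$s$-coarse* if, for every finite-valued Borel function $\beta$ on its target, there are Borel sets $K$ of measure arbitrarily close to $1$ such that, for a.e. $z$, all $n\ge n_0(z)$ and all $x,x'\in K_z$,
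$$\operatorname{dist}(f^n_zx,f^n_zx')\le e^{-sn}\ \Longrightarrow\ \beta\pi(z,x)=\beta\pi(z,x').$$

For a given $n$, the set of $z$ where either implication fails is analytic, hence $\eta$-measurable. After deleting from $K$ the fibres over a set of arbitrarily small measure, we may therefore assume that the implication holds for all $z$, with $n_0$ constant.

**Proposition 2.** *If $\pi$ is $s$-coarse and $0\le a<b\le1/s$, then almost surely*
$$\liminf_{t\to\infty}\frac{L_t(at)-L_t(bt)}t\ge(b-a)h(\pi).$$
*Here $h(\pi)$ is not assumed finite.*

*Proof.* Fix a finite-valued $\beta$, and put $\xi_n=\beta(Y_n)$ and $h_\beta=I(Z_{-1};\xi_0\mid Z_0)$. Relative entropy is the increasing limit of its values on a refining, generating sequence of finite partitions. So $\sup_\beta h_\beta=h(\pi)$, and it suffices to prove the bound with $h_\beta$.

Fix $\zeta\in(0,1)$. For each value $v$ of $\beta$, define
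$$\varphi(Z_{-1},v)=\zeta+(1-\zeta)\frac{\mathbb P(\xi_0=v\mid Z_{-1})}{\mathbb P(\xi_0=v\mid Z_0)},$$
with $0/0=0$. Then $\log\varphi(Z_{-1},\xi_0)$ is integrable, and
$$\varphi\ge\zeta,\qquad\mathbb E[\varphi(Z_{-1},v)\mid Z_0]\le1,\qquad\mathbb E\log\varphi(Z_{-1},\xi_0)\ge h_\beta+\log(1-\zeta).\tag{1}$$

Take $K$ and $n_0$ from the definition of $s$-coarse. Put $k=\lfloor at\rfloor$ and $k'=\lfloor bt\rfloor$. If $n_0\le l<k'$, every cell $q$ has diameter at most $e^{-sl}$. Hence $\beta\pi(z,\cdot)$ is constant on $K_z\cap(f^l_z)^{-1}q$.

Let $v_l(q,z)$ be this constant when that set has positive $m_z$-measure. In all other cases, including $l<n_0$, let it be a fixed value of $\beta$. Then $v_l(q,\cdot)$ is Borel, and almost surely
$$v_l(Q_t,Z_{-l})=\xi_{-l}\quad\text{whenever }l\in[n_0,k')\text{ is }K\text{-good}.\tag{2}$$

For each fixed cell $q$, set
$$\Pi(q)=\prod_{l=k}^{k'-1}\varphi\big(Z_{-l-1},v_l(q,Z_{-l})\big).$$
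This is a function of $Z_{-k'}$. By (1) and successive conditioning, $\mathbb E[\Pi(q)\mid Z_{-k}]\le1$. Conditioning first on $Z_{-k'}$ and then on $Z_{-k}$, we get
$$\mathbb E\left[\Pi(Q_t)\frac{p_k(Q_t)}{p_{k'}(Q_t)}\right]\le\mathbb E\sum_q\Pi(q)p_k(q)\le1 .$$
By (M), $L_t(k)-L_t(k')\ge\log\Pi(Q_t)-o(t)$.

Let $\psi_l=\log\varphi(Z_{-l-1},\xi_{-l})$ if $l$ is $K$-good, and $\psi_l=\log\zeta$ otherwise. This sequence is stationary, ergodic and integrable. By (1), (2) and Birkhoff's theorem,
$$\log\Pi(Q_t)\ge\sum_{l=k}^{k'-1}\psi_l-O(1)=(b-a)t\,\mathbb E\psi_0+o(t).$$
As $m(K)\to1$, we have $\mathbb E\psi_0\to\mathbb E\log\varphi(Z_{-1},\xi_0)$. Use (1) and let $\zeta\to0$. ∎

**Proposition 3.** *If $\pi$ is $s$-fine and $1/s<a<b$, then almost surely*
$$\limsup_{t\to\infty}\frac{L_t(at)-L_t(bt)}t\le(b-a)h(\pi).$$
*For $\pi(z,x)=x$, this also holds with $a=0$.*

*Proof.* We may assume $h(\pi)<\infty$. Then $\mathrm{law}(Y_0\mid Z_{-1})$ has a jointly measurable density $R(Z_{-1},\cdot)$ with respect to $\mathrm{law}(Y_0\mid Z_0)$. Put $R_l=R(Z_{-l-1},Y_{-l})$. The variable $\log R_l$ is integrable, with mean $h(\pi)$.

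By Bayes' rule, $R(\cdot,Y_0)$ is the density of $\mathrm{law}(Z_{-1}\mid Z_0,Y_0)$ with respect to $\mathrm{law}(Z_{-1}\mid Z_0)$. Write $\mathcal G_l=\sigma(Z_{-l},Y_{-l})$. By stationarity, for every cell $q$,
$$\mathbb E[p_{l+1}(q)/R_l\mid\mathcal G_l]\le\mathbb E[p_{l+1}(q)\mid Z_{-l}]=p_l(q).$$
Since $\pi$ is a quotient, the $\mathcal G_l$ increase and $R_l$ is $\mathcal G_{l+1}$-measurable, modulo null sets. Iterating gives
$$\mathbb E\left[\frac{p_{k'}(q)}{R_k\cdots R_{k'-1}}\,\Big|\,\mathcal G_k\right]\le p_k(q).\tag{3}$$

Take $K$ and $n_0$ from the definition of $s$-fine, and let $k\ge\max(n_0,t/s)$. Consider the $\mathcal G_k$-measurable set of cells
$$\mathcal N=\{q:\mathbb P(k\text{ is }K\text{-good and }X_0\in q\mid\mathcal G_k)>0\}.$$
Given $(Z_{-k},Y_{-k})=(z,y)$, each of these cells meets $f^k_z\{x\in K_z:\pi(z,x)=y\}$. That set has diameter at most $e^{-t}$, so $\#\mathcal N\le C$. By (3),
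$$\mathbb E\sum_{q\in\mathcal N}\frac{p_{k'}(q)}{p_k(q)R_k\cdots R_{k'-1}}\le C .$$
Almost surely $Q_t\in\mathcal N$ when $k$ is $K$-good. For such $k$, (M) and Birkhoff's theorem give
$$L_t(k)-L_t(k')\le\sum_{l=k}^{k'-1}\log R_l+o(t)=(k'-k)h(\pi)+o(t).$$

Apply this with $k'=\lfloor bt\rfloor$ and the last $K$-good time $k\le at$. This $k$ eventually exceeds $\max(n_0,t/s)$, and $L_t(at)\le L_t(k)+o(t)$ by Lemma 1(a). This proves the first claim. For the second, use (3) in the same way with $k=0$ and $\mathcal N=\{Q_t\}$. ∎

**Proposition 4.** *Let $0=\alpha_0<\dots<\alpha_p<\alpha_{p+1}=\infty$. Let $\pi_0,\dots,\pi_p$ be quotients with entropies $h_j$ and with $\pi_p(z,x)=x$. Suppose that $\pi_j$ is $s$-coarse for all $s>\alpha_j$ and, when $j<p$, is $s$-fine for all $0<s<\alpha_{j+1}$.*

*Then $h_j\le D\alpha_j$; in particular $h_0=0$. Moreover, for each $b>1/\alpha_1$, almost surely*
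$$\lim_{t\to\infty}\frac{L_t(0)-L_t(bt)}t=\Delta:=\sum_{j=1}^p\frac{h_j-h_{j-1}}{\alpha_j}.$$

*Proof.* Proposition 2 on $[0,1/s]$ and Lemma 1(b) give $h_j\le Ds$ for all $s>\alpha_j$. Put $a_j=1/\alpha_j$ for $1\le j\le p+1$. Since $h_0=0$, we have $\Delta=\sum_{j=1}^ph_j(a_j-a_{j+1})$.

Let $\varepsilon>0$ be small. For $1\le j\le p$, apply Proposition 2 to $\pi_j$ on $[(1-\varepsilon)a_{j+1},(1-\varepsilon)a_j]$. On the rest of $[0,b]$ use Lemma 1(a). Summing shows that the lower limit is at least $(1-\varepsilon)\Delta$.

Next, for $1\le j\le p$, apply Proposition 3 to $\pi_j$ on $[(1+\varepsilon)a_{j+1},(1+\varepsilon)a_j]$. Apply it also to $\pi_0$ on $[(1+\varepsilon)a_1,b]$. Summing shows that the upper limit is at most $(1+\varepsilon)\Delta$. ∎

## 3. Proof of Theorem B

We use a theorem of Zimmer [Zi, §3.2] (see also [BDL]): *the orbits of $\mathrm{PGL}(V)$ in the space of probabilities on a real projective space $\mathbf P(V)$ are locally closed.* Consequently, countably many invariant Borel sets separate these orbits.

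**Lemma 5.** *Suppose a projective system on $\mathbf P(V)$ satisfies $A(z)m_z=m_{Sz}$ a.e. Then $m_z=u(z)\rho$ a.e., where $u:\mathcal Z\to\mathrm{PGL}(V)$ is measurable and $\rho$ is a finite sum of smooth positive measures on compact submanifolds of a common dimension.*

*Proof.* By Zimmer's theorem and ergodicity, almost all $m_z$ lie in the orbit of a single measure $\rho$. A Borel section of the orbit map gives $u$.

Let $H$ be the stabilizer of $\rho$, so that $u(Sz)^{-1}A(z)u(z)\in H$. If $E$ is an $H$-invariant Borel set, then $\{(z,x):u(z)^{-1}x\in E\}$ is $F$-invariant and has measure $\rho(E)$. Thus $\rho(E)\in\{0,1\}$.

Choose a subspace $U$ of least dimension with $\rho(\mathbf PU)>0$. Distinct $H$-translates of $\mathbf PU$ have equal masses and null intersections. So there are finitely many of them, say $g_1\mathbf PU,\dots,g_N\mathbf PU$ with $g_i\in H$, and their union has full measure.

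The restriction $\rho_U$ of $\rho$ to $\mathbf PU$ gives no mass to proper subspaces. Its stabilizer $H_U$ in $\mathrm{PGL}(U)$ is therefore compact. Indeed, an unbounded sequence in $H_U$, once normalized, would have a nonzero singular limit point $g$. Since $\rho_U(\mathbf P\ker g)=0$, the measure $\rho_U$ would then be carried by $\mathbf P(\operatorname{im}g)$, which is impossible.

Elements of $H$ that preserve $U$ act on $\mathbf PU$ through $H_U$. So if $E\subset\mathbf PU$ is Borel and $H_U$-invariant, then $\bigcup_ig_iE$ is $H$-invariant and has measure $N\rho(E)$. Hence $\rho_U$ is $H_U$-ergodic. As $H_U$ is compact, $\rho_U$ is an invariant measure on a single $H_U$-orbit, which is a compact submanifold. Finally, $\rho=\sum_ig_i\rho_U$. ∎

Now consider any projective system. Restrict to $W^0_z$ and choose measurable orthonormal frames adapted to the filtration. This changes neither dimensions nor entropies. We may thus assume that $W^0=\mathbb R^d$ and that the $W^j$ and $\pi_j$ do not depend on $z$.

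Put $|w|_j=\operatorname{dist}(w,W^{j+1})$ and $\alpha_{p+1}=\infty$. As the distance between two lines we use the sine of their angle. This is the Euclidean distance for the embedding by suitably scaled orthogonal projections. For $x=[v]$ and $x'=[v']$ outside $\mathbf PW^1$,
$$\operatorname{dist}(x,x')=\min_{a\in\mathbb R}\frac{|v-av'|}{|v|},\qquad \operatorname{dist}_j(x,x'):=\operatorname{dist}(\pi_jx,\pi_jx')=\min_{a\in\mathbb R}\frac{|v-av'|_j}{|v|_j}.$$

**Step 1: the hypotheses of Proposition 4.** Write $A^n=A(S^{n-1}z)\cdots A(z)$. The cocycle on $W^j$ has top exponent $\lambda_j$, and the cocycle on $W^0/W^{j+1}$ has bottom exponent $\lambda_j$.

Fix $\varepsilon>0$. By the theorems of Oseledets and Egorov, there are a set $K$ of measure arbitrarily close to $1$ and constants $c\in(0,1)$ and $n_0$ with the following property. For $(z,[v])\in K$ with $|v|=1$, all $n\ge n_0$, all $0\le j\le p$ and all $w$,
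$$|v|_0\ge c,\qquad|A^nv|\ge e^{(\lambda_0-\varepsilon)n},$$
$$\|A^n|_{W^j}\|\le e^{(\lambda_j+\varepsilon)n},\qquad|A^nw|_j\ge e^{(\lambda_j-\varepsilon)n}|w|_j.$$
We claim that, for $x,x'\in K_z$ and $n\ge n_0$,
$$c\,e^{-(\alpha_j+2\varepsilon)n}\operatorname{dist}_j(x,x')\le\operatorname{dist}(A^nx,A^nx')\le e^{2\varepsilon n}\Big(\operatorname{dist}_j(x,x')+\tfrac2c\,e^{-\alpha_{j+1}n}\Big).\tag{4}$$

Let $v,v'$ be unit vectors spanning $x,x'$. Note that $|v|_j,|v'|_j\ge c$. For every $a$,
$$|A^n(v-av')|\ge e^{(\lambda_j-\varepsilon)n}|v-av'|_j\ge c\,e^{(\lambda_j-\varepsilon)n}\operatorname{dist}_j(x,x').$$
Dividing by $|A^nv|\le e^{(\lambda_0+\varepsilon)n}$ gives the left inequality.

For the right inequality, choose $a$ minimizing $|v-av'|_j$. Then $|a||v'|_j\le1$, so $|a|\le1/c$. Write $v-av'=w'+w$ with $w'\perp W^{j+1}$ and $w\in W^{j+1}$. We have $|w'|\le\operatorname{dist}_j(x,x')$ and $|w|\le2/c$. Apply $A^n$ and divide by $|A^nv|\ge e^{(\lambda_0-\varepsilon)n}$. This proves (4).

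Taking $\varepsilon$ small, the right inequality shows that $\pi_j$ is $s$-fine for $s<\alpha_{j+1}$.

Now let $s>\alpha_j$, take $2\varepsilon<s-\alpha_j$, and let $\beta$ be finite-valued. By inner regularity, we can shrink $K$ slightly so that $\pi_j(K)$ lies in finitely many disjoint compact sets, on each of which $\beta$ is constant. These sets are a positive distance apart. If $\operatorname{dist}(A^nx,A^nx')\le e^{-sn}$, the left inequality gives $\operatorname{dist}_j(x,x')\le c^{-1}e^{-(s-\alpha_j-2\varepsilon)n}$. For large $n$ this forces $\beta\pi_jx=\beta\pi_jx'$. So $\pi_j$ is $s$-coarse.

Proposition 4 therefore applies. Since $\pi_{j-1}$ is a function of $\pi_j$, the $h_j$ are nondecreasing. This proves part 1.

**Step 2: the neutral quotient.** Let $\bar m_z=(\pi_0)_*m_z$. The equality $h_0=0$ says that $A(z)\bar m_z=\bar m_{Sz}$ a.e. The system on $\mathbf P(W^0/W^1)$ is a factor of the original one, so it is ergodic. Lemma 5 gives $\bar m_z=u(z)\rho$ and proves part 2.

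In particular, $\rho(B(y,r))\le Cr^{\gamma_0}$ for all $y$ and $r$. Also, for $r\le1$, the support of $\rho$ can be covered by $Cr^{-\gamma_0}$ sets of diameter at most $r$.

**Step 3: the remaining term.** Fix $b>1/\alpha_1$. We show that $L_t(bt)/t\to\gamma_0$ almost surely.

By equivariance, $\mathrm{law}(Y^0_0\mid Z_{-k})=\bar m_{Z_0}$ for every $k$. Moreover, $\pi_0$ is Lipschitz near $X_0$. So for large $t$,
$$p_k(Q_t)\le\bar m_{Z_0}\big(B(Y_0^0,C'e^{-t})\big)\le C''e^{-\gamma_0t},$$
where the random constants do not depend on $t$ or $k$. This gives the lower bound.

For the upper bound, choose $b'\in(1/\alpha_1,b)$ and $\varepsilon$ with $(\alpha_1-2\varepsilon)b'>1$. Take $K$ of positive measure as in Step 1. Shrink it so that, on $K$, the element $u(z)$ stays in a compact set and $\pi_0x\in u(z)\operatorname{supp}\rho$.

Then $K_z$ is a union of at most $Ce^{\gamma_0(t+2\varepsilon k)}$ sets of $\operatorname{dist}_0$-diameter at most $e^{-t-2\varepsilon k}$. If $k\ge b't$ and $t$ is large, (4) with $j=0$ shows that $A^k$ maps each of these sets to a set of diameter at most $2e^{-t}$. Apply Lemma 1(b) at the last $K$-good time $k\le bt$, and then Lemma 1(a). We obtain
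$$L_t(bt)\le\gamma_0(1+2\varepsilon b)t+o(t).$$
Let $\varepsilon\to0$. Proposition 4 and Lemma 1(c) now prove part 3.

**Step 4: intermediate fibres.** Consider the projective system with base variable $(Z_n,Y^i_n)$ and fibre variable $Y^j_n$. It is a factor of the original system, hence ergodic. Its exponents are $\lambda_0,\dots,\lambda_j$, and its quotients are $Y^0,\dots,Y^j$.

The pairs $(Z_{-1},Y^i_{-1})$ and $(Z_{-1},Y^i_0)$ determine each other. So the new entropies are
$$h'_l=I(Z_{-1};Y^l_0\mid Z_0,Y^i_0),\qquad 0\le l\le j.$$
If $i=-1$, then $h_l'=h_l$ and $\gamma_0$ is unchanged. If $i\ge0$, then $h'_l=0$ for $l\le i$, and the chain rule gives $h'_l=h_l-h_i$ for $l>i$. In this case $Y^0$ is determined by the base, so the new $\gamma_0$ is zero. Part 3 for the new system is exactly part 4. ∎

## 4. Proof of Theorem A

Embed $\mathrm{Fl}_J$ equivariantly in $\mathbf P(V)$, where $V=\bigotimes_{j\in J}\Lambda^j\mathbb R^d$, by the Plücker and Segre maps. This embedding is smooth, algebraic and bi-Lipschitz. Put
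$$\mathcal Z=\mathrm{GL}_d(\mathbb R)^{\mathbb N}\times\mathrm{Fl}_{J'},\qquad S\big((g_n)_{n\ge0},F'\big)=\big((g_{n+1})_{n\ge0},g_0F'\big),$$
and let $A(z)$ be the action of $g_0$ on $V$.

Let $m$ be the image of $\mu^{\mathbb N}\otimes\nu$ obtained by recording the projection $F'$ of the flag in the base. It is invariant, and it is ergodic because $\nu$ is [Vi, Chapter 5]. We have $m_z=\nu_{F'}$ and $h(m)=\kappa$.

Set $\gamma(\alpha_j)=\gamma_j$, and $\gamma(\alpha)=0$ for all other $\alpha$. Theorem B gives exact dimensionality and both formulas. It remains to prove that $\gamma_j\le n(\alpha_j)$.

Let $N_z\subset\mathbf P(V)$ be the fibre of $\mathrm{Fl}_J$ over $F'$. We compute the Lyapunov exponents on $T_xN_z$ in two ways.

First, pass to the lift $\hat\nu$ and use orthonormal bases adapted to the complete flags. Then $g_0$ becomes an upper triangular matrix $T$ with $\mathbb E\log|T_{aa}|=\chi_a$. The space $T_xN_z$ becomes $\mathfrak p_{J'}/\mathfrak p_J$, where $\mathfrak p_J$ is the Lie algebra stabilizing the standard flag of type $J$. The derivative acts by $\operatorname{Ad}T$.

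The elementary matrices $E_{ba}$ with $(a,b)\in\Phi$ form a basis of this space. When they are ordered by $b-a$, the action is triangular, with diagonal entries $T_{bb}/T_{aa}$. The exponents of a log-integrable triangular cocycle are the mean logarithms of the moduli of its diagonal entries. So $-\alpha$ has multiplicity $n(\alpha)$ on $T_xN_z$.

Second, for $x\in\mathbf PW^0_z\setminus\mathbf PW^1_z$, put
$$E^j_x=\operatorname{Hom}\big(x,(W^j_z+x)/x\big)\subset\operatorname{Hom}(x,V/x)=T_x\mathbf P(V).$$
Thus $E^0_x=T_x\mathbf PW^0_z$ and $E^{j+1}_x=\ker D_x\pi_j$. The derivative of $A^n$ sends the tangent vector $v\mapsto w$ at $x=[v]$ to a vector of norm $|A^nv\wedge A^nw|/|A^nv|^2$. By Oseledets' theorem, at a.e. point $E^j_x$ consists of the vectors with exponent $\le-\alpha_j$, and $E^{j+1}_x$ of those with exponent $<-\alpha_j$.

Comparing the two computations, the a.e. constant numbers $e_j=\dim(T_xN_z\cap E^j_x)$ satisfy
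$$e_j-e_{j+1}=n(\alpha_j).$$

Condition on $(Z_0,Y_0^{j-1})=(z,y)$. Almost surely, $X_0$ lies in the semialgebraic set
$$\Sigma=\big\{x\in N_z\cap(\mathbf PW^0_z\setminus\mathbf PW^1_z):\ \pi_{j-1}x=y,\ \dim(T_xN_z\cap E^i_x)=e_i\text{ for }i=j,j+1\big\}.$$
Decompose $\Sigma$ into finitely many smooth semialgebraic manifolds [BCR]. Their tangent spaces lie in $T_xN_z\cap E^j_x$. So on each of them $\pi_j$ has rank at most $e_j-e_{j+1}$ everywhere.

Hence the semialgebraic set $\pi_j(\Sigma)$ has dimension at most $n(\alpha_j)$. By Theorem B(4), it carries an exact dimensional measure of dimension $\gamma_j$. Therefore $\gamma_j\le n(\alpha_j)$. ∎

## 5. Proof of Theorem C

Put $\alpha_0=0$. For fixed $z$ and $y\in M$, write $y_n=f^n_zy$.

### 5.1 Local estimates

Call $(z,x)$ *regular* if the following two conditions hold, where $B_n=D_{x_n}f_{S^nz}$.

* $\log^+\|f_{S^nz}\|_{C^{1+\theta}}=o(n)$.
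* There are splittings $T_{x_n}M=\bigoplus_{i=1}^pE^i_n$ with $B_nE^i_n=E^i_{n+1}$. For each $\varepsilon>0$ there are norms $\|\cdot\|_n$, each equal to the maximum of the norms of the components, such that
$$C_\varepsilon^{-1}|u|\le\|u\|_n\le C_\varepsilon e^{\varepsilon n}|u|,\qquad e^{-\alpha_i-\varepsilon}\le\frac{\|B_nw\|_{n+1}}{\|w\|_n}\le e^{-\alpha_i+\varepsilon}\quad(0\ne w\in E^i_n).$$

Almost every point is regular. The first condition follows from Birkhoff's theorem. The second is the existence of Lyapunov norms [Ar, §4.3], applied in the natural extension.

Fix a regular point $(z,x)$. For $y,y'\in M$, put
$$r_n=\max\{\operatorname{dist}(y_n,x_n),\operatorname{dist}(y_n',x_n)\},\qquad u_n=\exp_{x_n}^{-1}y_n-\exp_{x_n}^{-1}y'_n .$$
There are numbers $\Gamma_n=e^{o(n)}$ with the following property. If $r_n\le1/\Gamma_n$, then $u_n$ and $u_{n+1}$ are defined, their lengths are uniformly comparable to the corresponding distances, and the mean value inequality gives $|u_{n+1}-B_nu_n|\le\Gamma_nr_n^\theta|u_n|$.

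Consequently, given $\sigma,\tau>0$ and $0<\varepsilon<\theta\sigma$, for all large $n$ and all $y,y'$,
$$r_n\le e^{-\sigma n}\ \Longrightarrow\ \|u_{n+1}-B_nu_n\|_{n+1}\le\tau\|u_n\|_n.\tag{5}$$

Define the *basin* of $x$ by $\mathcal B(x)=\{y:\liminf_n\frac1n\log\operatorname{dist}(y_n,x_n)<0\}$.

**Lemma 6.** *The basin is open. Uniformly for $y$ in a compact subset of it, $\operatorname{dist}(y_n,x_n)\le e^{-\alpha_1n/2}$ for all large $n$. Basins of regular points in the same fibre are equal or disjoint.*

*Proof.* Let $0<s\le\alpha_1/2$. Use (5) with $y'=x$, $\sigma=s/2$, $\varepsilon=\theta s/4$, and $\tau$ so small that $e^{-\alpha_1+\varepsilon}+\tau\le e^{-3\alpha_1/4}$. If $k$ is large and $r_k<e^{-sk}$, induction on $n\ge k$ gives
$$\|u_n\|_n\le e^{-3\alpha_1(n-k)/4}\|u_k\|_k,\qquad r_n\le Ce^{-3\alpha_1(n-k)/4}e^{-3sk/4}\le e^{-\sigma n}.$$
The condition $r_k<e^{-sk}$ is open in $y$. Each point of the basin satisfies it for some $s$ and arbitrarily large $k$. This proves the first two claims.

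If two basins meet, the orbits of their centres approach each other exponentially fast. The basins then coincide. ∎

**Lemma 7.** *Let $E$ be a compact set of regular points in the fibre over $z$, and let $0\le j\le p$.*

(i) *Suppose that $y^{(i)}\to y$ and $y'^{(i)}\to y'$ in $E$, that $k_i\to\infty$, and that $\operatorname{dist}(y^{(i)}_{k_i},y'^{(i)}_{k_i})\le e^{-sk_i}$ for a fixed $s>\alpha_j$. Then $y\sim_jy'$.*

(ii) *If $j<p$ and $s<\alpha_{j+1}$, there is $n_0$ such that $\operatorname{dist}(y_n,y_n')\le e^{-sn}$ for all $n\ge n_0$ and all $y\sim_jy'$ in $E$.*

*Proof.* By Lemma 6, the basins split $E$ into finitely many compact pieces. In (i), pass to a subsequence so that each of the two sequences stays in one piece. The orbits of the two centres are then exponentially close at the times $k_i$, so the pieces coincide. In (ii), equivalent points lie in the same basin. We may therefore assume that $E\subset\mathcal B(x)$.

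Take $\varepsilon$ small, and then $\tau$ small in terms of $\varepsilon$. By Lemma 6, there is $N$ such that the conclusion of (5) holds for all $n\ge N$ and all $y,y'\in E$.

Write $u_n=u_n^++u_n^-$, with $u^+_n\in\bigoplus_{i\le j}E_n^i$ and $u^-_n\in\bigoplus_{i>j}E_n^i$. Call $n\ge N$ *slow* if $\|u^+_n\|_n>\|u^-_n\|_n$. By (5),
$$\|u^-_{n+1}\|_{n+1}\le e^{-\alpha_{j+1}+2\varepsilon}\|u_n\|_n\quad\text{for all }n\ge N,$$
$$\|u^+_{n+1}\|_{n+1}\ge e^{-\alpha_j-2\varepsilon}\|u_n\|_n\quad\text{for slow }n.$$
When $j=p$, the first line is replaced by $u^-_{n+1}=0$.

It follows that every time after a slow time is slow. Let $N\le l\le k$. If $l$ is slow, apply the second inequality from $l$ to $k$. If $l$ is not slow, then no time in $[N,l]$ is slow, and we apply the first inequality from $N$ to $l$. In either case,
$$\|u_l\|_l\le\max\Big\{e^{(\alpha_j+2\varepsilon)(k-l)}\|u_k\|_k,\ e^{-(\alpha_{j+1}-2\varepsilon)(l-N)}\|u_N\|_N\Big\},\tag{6}$$
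where the second term is absent if $j=p$.

For (i), apply (6) to the $i$-th pair, with $k=k_i$ and $l$ fixed. If $3\varepsilon<s-\alpha_j$, the first term tends to zero. For $j=p$ we get $y_l=y'_l$, so $y=y'$. For $j<p$ we get
$$\operatorname{dist}(y_l,y'_l)\le C e^{-(\alpha_{j+1}-2\varepsilon)l}\qquad(l\ge N),\tag{7}$$
where $C$ does not depend on $y,y'\in E$. Since $\varepsilon$ is arbitrary, $y\sim_jy'$.

For (ii), let $k\to\infty$ in (6) for the pair $y\sim_jy'$. The first term again tends to zero, so (7) holds. Choose $2\varepsilon<\alpha_{j+1}-s$. ∎

### 5.2 The quotients

Put $\pi_p(z,x)=x$, and fix $j<p$. Give $\mathcal Z$ a Polish topology, with the same Borel sets, in which all the maps $z\mapsto f^n_z\in C(M,M)$ are continuous [Ke, §13]. Choose increasing compact sets $K^i\subset\mathcal Z\times M$ of regular points whose union $K^\infty$ has full measure.

Fix $s\in(\alpha_j,\alpha_{j+1})$. By Lemma 7, two points of $K^\infty_z$ are $\sim_j$-equivalent exactly when their distance at time $n$ is at most $e^{-sn}$ for all large $n$. So the fibrewise relation $\sim_j$ is a $\sigma$-compact subset of $K^\infty\times K^\infty$. It follows that the saturation in $K^\infty$ of any compact subset is $\sigma$-compact, hence Borel.

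Consider the sets $K^i\cap(\mathcal Z\times\overline O)$, where $O$ runs through a countable base of $M$. Let $\pi_j:K^\infty\to\{0,1\}^{\mathbb N}$ list the indicators of their saturations. This map is Borel and constant on classes.

It also separates the classes in each fibre. Indeed, suppose that $x\not\sim_jx'$ in $K^i_z$. By Lemma 7(i), the class of $x'$ meets $K^i_z$ in a closed set. Some $\overline O$ containing $x$ misses that set, and the corresponding indicator distinguishes $x$ from $x'$.

The map $f_z$ sends equivalent points to equivalent points. Thus, on a set of full measure, $\pi_j\circ F$ is constant on the level sets of $(z,x)\mapsto(z,\pi_j(z,x))$. Disintegrating over this map shows that $\pi_j$ is a quotient. Likewise, $\pi_j$ is a.e. a Borel function of $(z,\pi_{j+1})$, so $h_j\le h_{j+1}$.

### 5.3 Conclusion

For $j<p$, Lemma 7(ii) shows that $\pi_j$ is $s$-fine whenever $s<\alpha_{j+1}$.

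Let $j\le p$, let $s>\alpha_j$, and let $\beta$ be finite-valued. By Lusin's theorem, $\beta\pi_j$ is continuous on a compact set $K\subset K^\infty$ of measure arbitrarily close to $1$. Suppose that, for some $z$, the implication defining $s$-coarseness fails for infinitely many $n$. Take a limit $(y,y')$ of the offending pairs in $K_z$. Continuity gives $\beta\pi_j(z,y)\ne\beta\pi_j(z,y')$, whereas Lemma 7(i) gives $y\sim_jy'$. This contradiction shows that $\pi_j$ is $s$-coarse.

Proposition 4 now applies. By Lemma 1(c), it remains to show that $L_t(bt)=o(t)$ for $b>1/\alpha_1$.

Choose $s\in(1/b,\alpha_1)$ and a set $K=K^i$ of positive measure. Each $K_z$ meets finitely many basins. Points of $K_z$ in the same basin are $\sim_0$-equivalent, by Lemmas 6 and 7(i). So by Lemma 7(ii), for all large $k$ the set $f^k_z(K_z)$ does not contain $k$ points at mutual distances greater than $e^{-sk}$.

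As in §2, we may shrink $K$ so that this holds for all $z$ and all $k\ge n_0$. Then $f^k_z(K_z)$ meets at most $Ck$ cells whenever $k\ge\max(n_0,t/s)$. Apply Lemma 1(b) at the last $K$-good time $k\le bt$, and then Lemma 1(a). This gives $L_t(bt)=o(t)$. ∎
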